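\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amssymb,amsfonts}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Pf}{\operatorname{Pf}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\hd}[1]{\medskip\noindent\textbf{#1}}

\begin{document}
\title{On volume-minimizing cycles in unitary and orthogonal groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the homological Plateau problem for the primitive classes of the unitary and orthogonal groups. For $k\geq 10^4$ and every $N\geq k+1$, we compute the comass of the bi-invariant form
$$\tr\,(g^{-1}dg)^{2k+1}$$
on $U(N)$. We prove that the Pontryagin cycle, a suspension of $\C P^k$, has least volume in its homology class and is the only minimizer up to translations. As applications, the subgroup $SU(n-1)\subset SU(n)$ is homologically volume-minimizing for $n>10^4$, and we obtain the sharp norm inequality for the standard polynomial in $2k$ Hermitian matrices. For all large odd $k$ we also compute the comass on $SO(N)$, and we show that $SO(k)\subset SO(k+2)$ is volume-minimizing. Finitely many degrees are left open.
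\end{abstract}

\tableofcontents

\section{Introduction}
\subsection{Background and earlier work}

Let $G$ be a compact Lie group with a bi-invariant metric. Its real cohomology is an exterior algebra on bi-invariant forms of odd degree. For $G=U(N)$ these are the forms
\begin{equation}\label{trace}
\tr\,(g^{-1}dg)^{2k+1},\qquad 0\leq k\leq N-1,
\end{equation}
and cycles dual to them were constructed by L. Pontryagin \cite{Po39}. The \emph{homological Plateau problem} asks for the cycles of least volume in these classes. Its study in Lie groups goes back to A. T. Fomenko \cite{Fo72} and Dao Trong Thi \cite{Da77}; see also \cite{DF91}. To use \eqref{trace} as a calibration (cf.\ \cite{HL82}) one has to know its comass, that is, its maximum over a Grassmannian whose dimension grows with both $k$ and $N$.

For $k=1$ the answer is classical. H. Tasaki \cite{Ta85} showed that the Cartan $3$-form calibrates the three-dimensional subgroup belonging to a longest root, and uniqueness was proved in \cite{OT86}. In $U(N)$ the underlying estimate is $\|[A,B]\|\leq\sqrt2\,\|A\|\|B\|$ (cf.\ \cite{BW08}). For further results on minimizing cycles in Lie groups, see X. Liu \cite{Li95a}, \cite{Li95b}. Cycles of Pontryagin type in real Stiefel manifolds were studied by S. Pedersen \cite{Pe93}. Apart from the Cartan form and some groups of small rank, we know of no case in which the comass of \eqref{trace} on a unitary or orthogonal group has been determined.

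One step of our proof resembles an idea of H. Cui and X. Xu \cite{CX24}. In G. Lawlor's directed slicing \cite{La98}, a surface is shown to be minimizing by checking that a weighting function attains its minimum on it. This fails for certain determinantal varieties \cite{KL99}. Cui and Xu showed that in some of these cases the failure can be \emph{compensated} by an additional radial factor, which changes the functional. We compensate the weighting function of a slicing that has been averaged over the group. The averaging allows us to change the weight while the functional stays the same.

Averaging of slicings is the method of integral geometry. It was applied to Grassmannians by H. V. L\^e \cite{Le93}. Recently Z. Liu \cite{Li26} used averaged projections for the Veronese cone, and Cui, Jiao and Zhu \cite{CJZ26} used them for the remaining determinantal varieties.

\subsection{Definitions of trace forms, Pontryagin cycles and minimizing cycles}

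For a complex matrix we put $\|A\|^2=\tr A^*A$. The operator norm and the trace norm are written $\|A\|_{\op}$ and $\|A\|_1$. Let $\mathcal H_N$ be the space of Hermitian $N\times N$ matrices, so that $\mathfrak u(N)=i\mathcal H_N$. All matrix groups carry the metric induced by $\|\cdot\|$.

\hd{Definition 1.1.} \textit{The standard polynomial is
$$S(A_1,\ldots,A_m)=\sum_{\pi\in\mathfrak S_m}\operatorname{sgn}(\pi)\,A_{\pi(1)}\cdots A_{\pi(m)}.$$
The normalized trace form $\varphi_k$ is the bi-invariant form on $U(N)$ given by
$$\varphi_k(iA_0,\ldots,iA_{2k})=\frac{i^k}{k!\sqrt{1+1/k}}\,\tr\big(A_0\,S(A_1,\ldots,A_{2k})\big),\qquad A_j\in\mathcal H_N.$$}

Cyclic permutations of $2k+1$ letters are even, so
$$\tr S(A_0,\ldots,A_{2k})=(2k+1)\tr\big(A_0S(A_1,\ldots,A_{2k})\big).$$
Thus $\varphi_k$ is alternating and is a constant multiple of \eqref{trace}. It is real because $i^kS(A_1,\ldots,A_{2k})$ is Hermitian, and it is closed because it is bi-invariant. The link between $S$ and the cohomology of $U(N)$ is due to B. Kostant \cite{Ko58}.

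\hd{Definition 1.2.} \textit{Let $V\subset\C^N$ be a complex subspace of dimension $k+1$, with orthogonal projection $\Pi_V$, and let $f\in V$ be a unit vector. The model plane of $(f,V)$ is
$$\xi(f,V)=\R\Big(ff^*-\frac{\Pi_V}{k+1}\Big)\oplus\{vf^*+fv^*:\ v\in V,\ v\perp f\}\subset\mathcal H_N.$$
The Pontryagin cycle $P_k\subset SU(k+1)\subset U(N)$ is the set of the matrices
$$c(s,f)=e^{-is/(k+1)}\big(I+(e^{is}-1)ff^*\big),\qquad 0\leq s\leq2\pi,\quad [f]\in\C P^k.$$}

We correct the determinant by a scalar factor, which makes $P_k$ invariant under conjugation by $U(k+1)$. It is a suspension of $\C P^k$ and is an analytic submanifold away from its two vertices, so it is an integral cycle of dimension $2k+1$. Products of cohomology classes of positive degree vanish on a suspension, so its class is primitive.

\hd{Definition 1.3.} \textit{An integral cycle is volume-minimizing if no normal cycle with real coefficients in the same real homology class has smaller mass.}

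\medskip
We use the fundamental theorem of calibrations \cite{HL82}. If a closed form of comass one restricts to the volume form of a cycle $X$, then $X$ is volume-minimizing, and every homologous cycle of the same mass is calibrated by that form.

\subsection{Main results and organization}

We begin with the comass on the unitary groups.

\hd{Theorem 1.4.} \textit{Let $k\geq10^4$ and $N\geq k+1$. Then $\varphi_k$ has comass one on $U(N)$, and the planes on which $\varphi_k=\pm1$ are exactly the planes $i\xi(f,V)$. Moreover, all $A_1,\ldots,A_{2k}\in\mathcal H_N$ satisfy the sharp inequality
\begin{equation}\label{main}
\|S(A_1,\ldots,A_{2k})\|\leq k!\,\sqrt{1+\tfrac1k}\;\|A_1\|\cdots\|A_{2k}\|.
\end{equation}}

This solves the Plateau problem in the primitive classes of these degrees, for all $N$ at once.

\hd{Theorem 1.5.} \textit{Let $k\geq10^4$ and $N\geq k+1$. Then $P_k$ is volume-minimizing in $U(N)$, hence also in $SU(N)$, and
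$$\operatorname{vol}(P_k)=\sqrt{\frac{k}{k+1}}\,\binom{2k}{k}\frac{(2\pi)^{k+1}}{k!}.$$
Every homologous integral cycle of the same mass is a translate $gP_kh$, with $g,h\in U(N)$.}

\medskip
Passing to the Hodge dual, we have

\hd{Corollary 1.6.} \textit{For $n>10^4$, the subgroup $SU(n-1)$ is volume-minimizing in $SU(n)$. Every homologous integral cycle of the same mass is a translate $g\,SU(n-1)\,h$.}

\medskip
On the orthogonal groups $\varphi_k$ vanishes for even $k$. For odd $k$, the comass depends on $N$ until $N$ reaches $2k+2$.

\hd{Theorem 1.7.} \textit{There is an absolute constant $k_1$ with the following property. If $k\geq k_1$ is odd and $N\geq k+2$, then the comass of $\varphi_k$ on $SO(N)$ equals
$$2^{\frac12-k}\sqrt{\frac{k^2+r}{k^2+k}},\qquad r=\min\{k,\,N-k-2\}.$$}

\hd{Corollary 1.8.} \textit{Let $k\geq k_1$ be odd. Then $SO(k)$ is volume-minimizing in $SO(k+2)$. For $N\geq2k+2$, the cycle $P_k\subset SU(k+1)\subset SO(2k+2)$ is volume-minimizing in $SO(N)$.}

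\medskip
Some restriction on $k$ is necessary. Inequality \eqref{main} holds for $k=1$, but it is false for $k=2$ and $N\geq4$. Indeed, four anticommuting Hermitian unitary $4\times4$ matrices $\gamma_j$ give $\|S(\gamma_1/2,\ldots,\gamma_4/2)\|=3>\sqrt6$. We have not optimized the number $10^4$ or computed $k_1$. The ranges $3\leq k<10^4$ for $U(N)$ and $k<k_1$ for $SO(N)$ are \textbf{not} settled here.

In Section 2 we write $S$ as an average of Jacobians, with and without compensation, and estimate these averages. In Section 3 we treat the model frames exactly. We then show that an estimate which is correct only up to a constant factor, but holds on a large complex disc, forces an extremal frame to be a model frame. The theorems are proved in Section 4.

\section{Averaged slicings}
\subsection{Slicings and their compensation}

Let $A_1,\ldots,A_{2k}$ be complex $N\times N$ matrices, not necessarily Hermitian, and let $S=S(A_1,\ldots,A_{2k})$. For an orthogonal projection $K$ and $w\in\C^N$, define a skew $2k\times2k$ matrix and its Pfaffian by
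$$(M_K)_{jl}=w^*(A_jKA_l-A_lKA_j)w,\qquad p_K(w)=\Pf M_K.$$

These Pfaffians are Jacobians of slicings. Suppose that $N=k+1$, that $w$ and $h$ are unit vectors, and that the $A_j$ are Hermitian and orthonormal. Then $2^{-k}|p_I|$ is the Jacobian of $g\mapsto[gw]\in\C P^k$ on the plane spanned by the $iA_j$. For $K=I-hh^*$, the number $2^{-k}|p_K|$ is the Jacobian of $g\mapsto Kgw\in h^\perp$. Lawlor's weighting functions are reciprocals of Jacobians of this kind.

From now on $w$ is a standard complex Gaussian vector, with $\E\,ww^*=I$.

\hd{Proposition 2.1.} \textit{For every complex matrix $H$ and every unit vector $h$,
\begin{align}
\tr(HS)&=\E\big[(w^*Hw-\tr H)\,p_I(w)\big],\label{raw}\\
h^*Sh&=\E\,p_{I-hh^*}(w).\label{comp}
\end{align}}

\hd{Proof.} We use anticommuting generators $\epsilon_1,\ldots,\epsilon_{2k}$, as in S. Rosset's proof of the Amitsur--Levitzki theorem \cite{Ro76}. Put $\theta=\sum\epsilon_jA_j$. The coefficient of $\epsilon_1\cdots\epsilon_{2k}$ in $(I-\theta^2)^{-1}$ is $S$. Its coefficient in $\exp(w^*\theta K\theta w)$ is $p_K(w)$.

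The Gaussian formulas
$$\E\,e^{w^*Zw}=\det(I-Z)^{-1},\qquad \E\big[w^*Hw\,e^{w^*Zw}\big]=\frac{\tr\big(H(I-Z)^{-1}\big)}{\det(I-Z)}$$
are identities of power series in the entries of $Z$. Hence they hold when these entries are commuting nilpotents.

If $X$ and $Y$ have odd entries, then $\tr(XY)^j=-\tr(YX)^j$. Since $\log\det(I-Z)=-\sum_j\tr Z^j/j$, it follows that
$$\det(I-\theta^2)=1,\qquad\det(I-\theta K\theta)^{-1}=\det(I-K\theta^2).$$
Taking $Z=\theta^2$ gives $\E\,p_I=0$ and $\E[w^*Hw\,p_I]=\tr(HS)$. This proves \eqref{raw}. For $K=I-hh^*$ we get
$$\E\,e^{w^*\theta K\theta w}=\det(I-\theta^2+hh^*\theta^2)=1+h^*\theta^2(I-\theta^2)^{-1}h=h^*(I-\theta^2)^{-1}h.$$
The top coefficient of this identity is \eqref{comp}. $\Box$

\hd{Remark 2.2.} \textit{Formula \eqref{raw} is a composite weight: the Jacobian $p_I$ times a scalar factor. On the model frames of Section 3, with $H=ff^*$, that factor has size about $k$ where the integrand is concentrated. Taking absolute values therefore loses a power of $k$. Formula \eqref{comp} is the compensation. It changes the slicing so that the scalar factor disappears and the average is preserved.}

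\subsection{Estimates for the weights}

Put
$$Q=\frac1{2k}\sum_{j=1}^{2k}(A_j^*A_j+A_jA_j^*).$$
Write $w=(x_1+ix_2)/\sqrt2$ with $x_1,x_2\in\R^N$. Then $W=(x_1,x_2)$ is a real standard Gaussian $N\times2$ matrix.

\hd{Lemma 2.3.} \textit{\emph{(1)} For every orthogonal projection $K$ we have $|p_K(w)|\leq(w^*Qw)^k$.}

\textit{\emph{(2)} Suppose that $A_j^T=-A_j$ for all $j$, so that $Q$ is real. Put
$$\Delta=\sqrt{\det W^TQW},\qquad L_h=\sum_j\big(|h^*A_jw|^2+|h^*A_j^*w|^2\big).$$
Then $|p_I|\leq\Delta^k$ and $|p_{I-hh^*}|\leq(\Delta+L_h/2k)^k$.}

\hd{Proof.} The inequality of arithmetic and geometric means, applied to the singular values, gives $|\Pf M|\leq(\|M\|_1/2k)^k$. Let $X$ and $Y$ have the columns $KA_j^*w$ and $KA_jw$. Then $M_K=X^*Y-(X^*Y)^T$, so
$$\|M_K\|_1\leq2\|X\|\|Y\|\leq\|X\|^2+\|Y\|^2.$$
This proves (1). It also gives $\|M_{hh^*}\|_1\leq L_h$.

In case (2) the commutators are skew-symmetric, so $(M_I)_{jl}=i\,x_1^T[A_j,A_l]x_2$. The same argument gives
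$$\|M_I\|_1\leq\sum_j(|A_jx_1|^2+|A_jx_2|^2)=k\tr W^TQW.$$
The matrix $M_I$ does not change when $W$ is replaced by $Wg$ with $g\in SL_2(\R)$. Therefore
\begin{equation}\label{inf}
\frac{\|M_I\|_1}{2k}\leq\inf_{g\in SL_2(\R)}\frac12\tr(g^TW^TQWg)=\Delta.
\end{equation}
Finally, $M_{I-hh^*}=M_I-M_{hh^*}$. $\Box$

\hd{Lemma 2.4.} \textit{Let $y$ be a standard complex Gaussian vector of any dimension. Let $0\leq D\leq\delta I$, where $0<\delta<1$, and suppose that $\tr D\leq m$. Then, for every complex matrix $H$,
$$\E\,e^{y^*Dy}\leq(1-\delta)^{-m/\delta},\qquad
\E\big[|y^*Hy-\tr H|\,e^{y^*Dy}\big]\leq(1-\delta)^{-m/\delta}\,\frac{\sqrt{1+\delta m}}{1-\delta}\,\|H\|.$$}

\hd{Proof.} The first expectation equals $\det(I-D)^{-1}$, and the bound follows from the convexity of $-\log(1-x)$ on $[0,\delta]$.

After normalization, the weight $e^{y^*Dy}$ gives a Gaussian law with covariance $\Sigma=(I-D)^{-1}$. Under this law $y^*Hy-\tr H$ has mean $\tr H(\Sigma-I)$, of modulus at most $\|H\|\sqrt{\delta m}/(1-\delta)$. Its variance is $\tr(H\Sigma H^*\Sigma)\leq\|H\|^2/(1-\delta)^2$. Now apply the Cauchy--Schwarz inequality. $\Box$

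\section{Extremal frames}

We treat two cases together, with $k\geq10$.

\medskip
(U) $\mathcal V=\mathcal H_N$, $N\geq k+1$ and $d=1$. A \emph{core} is a complex line $E\subset\C^N$.

(O) $\mathcal V$ is the space of purely imaginary Hermitian matrices, $k$ is odd, $N\geq k+2$ and $d=2$. A \emph{core} is the complexification $E$ of a real $2$-plane.

\medskip
A \emph{frame} is an orthonormal $2k$-tuple in $\mathcal V$. It is \emph{off-diagonal} if, for some core $E$, all its members map $E$ into $E^\perp$ and $E^\perp$ into $E$. Let $\mu$ be the maximum of $\|S\|/k!$ over all frames, and let $\mu_0\leq\mu$ be the maximum over the off-diagonal ones.

For any frame, $i^kS$ belongs to $\mathcal V$. It is orthogonal to the frame, since $\varphi_k$ is alternating. Hence the comass of $\varphi_k$ on $i\mathcal V$ equals $\mu/\sqrt{1+1/k}$. Call a $(2k+1)$-plane $\eta\subset\mathcal V$ \emph{extremal} if this comass is attained on $i\eta$. By the equality case of the Cauchy--Schwarz inequality, every orthonormal basis of an extremal plane satisfies
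\begin{equation}\label{crit}
i^kS(A_1,\ldots,A_{2k})=\pm\mu\,k!\,A_0.
\end{equation}

\subsection{Off-diagonal frames}

\hd{Lemma 3.1.} \textit{Let $f$ be a unit vector, and let $A_j=(v_jf^*+fv_j^*)/\sqrt2$, $1\leq j\leq2k$, be orthonormal, where $v_j\perp f$. Then
$$S=\pm i^k\big(k!\,p\,ff^*-(k-1)!\,H\big),$$
where $0\leq p\leq1$ and $H$ is a Hermitian operator on the complex span of the $v_j$. There is an orthogonal projection $\Pi$ of rank $k$ in that span such that
$$\|H\|^2\leq k,\qquad\|H-\Pi\|\leq\sqrt{2k}\,(1-p).$$
Moreover, $p=1$ if and only if the real span of the $v_j$ is a complex subspace.}

\hd{Proof.} The $v_j$ are orthonormal over $\R$. An orthogonal change of the frame changes $S$ at most by a sign, so we may put the skew form $\operatorname{Im}v_j^*v_l$ in normal form. Then $v_{2j-1}^*v_{2j}=ic_j$ with $0\leq c_j\leq1$, and vectors from different pairs are Hermitian orthogonal.

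Put $\psi=2^{-1/2}\sum\epsilon_jv_j$ and $\psi^*=2^{-1/2}\sum\epsilon_jv_j^*$. Then $\theta=\psi f^*+f\psi^*$, and
$$\theta^{2k}=\omega^kff^*+\omega^{k-1}\psi\psi^*,\qquad\omega=\psi^*\psi=i\sum_jc_j\,\epsilon_{2j-1}\epsilon_{2j}.$$
This gives the formula for $S$, with
$$p=\prod_jc_j,\qquad p_j=\prod_{l\neq j}c_l,\qquad H=\sum_jp_j\,\frac i2\,(v_{2j-1}v_{2j}^*-v_{2j}v_{2j-1}^*).$$

The vectors $z_j^\pm=(v_{2j-1}\mp iv_{2j})/2$ are mutually orthogonal, and $|z_j^\pm|^2=(1\pm c_j)/2$. In terms of them,
$$H=\sum_jp_j\big(z_j^+(z_j^+)^*-z_j^-(z_j^-)^*\big).$$
So $\|H\|^2\leq\sum(1+c_j^2)/2\leq k$. Let $\Pi$ project onto the span of the $z_j^+$. The bound for $H-\Pi$ follows from
$$p\leq p_j\,\frac{1+c_j}2\leq1,\qquad0\leq p_j\,\frac{1-c_j}2\leq1-p.$$
Finally, $p=1$ means that $v_{2j}=iv_{2j-1}$ for all $j$. $\Box$

\hd{Lemma 3.2.} \textit{In case \emph{(U)}, $\mu_0^2=1+1/k$, and this value is attained exactly when $p=1$. In case \emph{(O)}, $\mu_0^2=2^{1-2k}(1+r/k^2)$, where $r=\min\{k,N-k-2\}$.}

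\hd{Proof.} Case (U) follows at once from Lemma 3.1.

In case (O), choose an orthonormal basis $f,\bar f$ of $E$. The off-diagonal frames are the tuples
$$A_j=\big(\hat A_j-\overline{\hat A_j}\big)/\sqrt2,$$
where the $\hat A_j$ are as in Lemma 3.1 with $v_j\in E^\perp$. The entries of $\psi$ are odd, so $\psi^T\psi=0$. Hence both products of $\hat\theta=\sum\epsilon_j\hat A_j$ with its complex conjugate vanish, and $S=2^{-k}(\hat S+\overline{\hat S})$. Since $k$ is odd,
$$\|S\|^2=4^{-k}(k-1)!^2\,\big(2k^2p^2+\|H-\bar H\|^2\big).$$

The ranges of $\Pi$ and $\bar\Pi$ lie in $E^\perp\cong\C^{N-2}$, so they meet in dimension at least $k-r$. Thus $\|\Pi-\bar\Pi\|^2=2k-2\tr\Pi\bar\Pi\leq2r$. The last bracket is therefore at most
$$2k^2p^2+\big(\sqrt{2r}+2\sqrt{2k}\,(1-p)\big)^2.$$
This is a convex function of $p$. It equals $2k^2+2r$ at $p=1$, and it is at most $18k<2k^2$ at $p=0$. The value $2k^2+2r$ is attained when the $v_j$ span the sum of $\R^{k-r}\otimes\C$ and an isotropic complex $r$-plane in an orthogonal copy of $\R^{2r}\otimes\C$. $\Box$

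\subsection{A complex deformation of an extremal frame}

Let $\eta$ be an extremal plane. The matrix $P=\sum_{j=0}^{2k}A_j^2$ does not depend on the orthonormal basis of $\eta$, and it is real in case (O). Let $\lambda_1\geq\lambda_2\geq\cdots$ be its eigenvalues. Let $E$ be a core spanned by eigenvectors for the $d$ largest ones. With respect to $E\oplus E^\perp$, write
$$A_j=\begin{pmatrix}a_j&u_j^*\\u_j&C_j\end{pmatrix}.$$
In both cases the block $a_j$ lies in a real vector space of dimension one. So we can choose the basis with $a_1=\cdots=a_{2k}=0$.

With all sums taken over $1\leq j\leq2k$, put
$$\sigma=\sum\|C_j\|^2,\qquad\nu=2\|u_0\|^2\leq1,\qquad\tau=\sigma+\nu,$$
$$U=\sum u_ju_j^*,\qquad G=\sum C_j^2,\qquad b=\sum C_ju_j.$$
Our aim is to prove that $\tau=0$. We record that
\begin{equation}\label{basic}
\tr U=k-\frac\sigma2,\qquad U\leq dI,\qquad\|b\|^2\leq\nu,\qquad\lambda_1+\cdots+\lambda_d\leq k+1-\frac\sigma2.
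\end{equation}
The first and last relations follow from $\|A_j\|=1$. The second follows from Bessel's inequality
\begin{equation}\label{bessel}
\sum|v^*A_jt|^2\leq|v|^2|t|^2.
\end{equation}
For the third, $P$ preserves $E$, so $b=-u_0a_0-C_0u_0$, and $\|a_0\|+\|C_0\|\leq\sqrt2$.

For $z\in\C$ define
$$A_j(z)=\begin{pmatrix}0&u_j^*\\u_j&zC_j\end{pmatrix},\qquad S(z)=S(A_1(z),\ldots,A_{2k}(z)).$$
Let $S^{\rm d}(z)$ be the block-diagonal part of $S(z)$, and let $S_{21}(z)$ be its lower left block. For $|z|=R$, the matrix $Q$ of Section 2.2 formed from the $A_j(z)$ satisfies
\begin{equation}\label{Qz}
kQ_z=\begin{pmatrix}\sum u_j^*u_j&(\operatorname{Re}z)\,b^*\\(\operatorname{Re}z)\,b&U+R^2G\end{pmatrix}\leq\begin{pmatrix}I+\sum u_j^*u_j&0\\0&F\end{pmatrix},
\end{equation}
where $F=U+R^2(G+bb^*)$. By \eqref{basic},
\begin{equation}\label{F}
\tr F\leq k-\frac\sigma2+R^2\tau,\qquad\|F\|_{\op}\leq d+R^2\tau.
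\end{equation}

\hd{Proposition 3.3.} \textit{Put $\mathcal E=\mu_0\,k!\,e^{-\sigma/2}$. Suppose that $R\geq2$, and that $\|S^{\rm d}(z)\|\leq\alpha\mathcal E$ and $\|S_{21}(z)\|\leq\beta\mathcal E$ for $|z|=R$. Then
$$R^2\tau\leq\tfrac83\alpha+4\beta^2.$$}

\hd{Proof.} Conjugation by $\diag(-I,I)$ takes $A_j(z)$ to $-A_j(-z)$, and hence takes $S(z)$ to $S(-z)$. Thus $S^{\rm d}$ is an even polynomial and $S_{21}$ is an odd one.

The $A_j(0)$ are off-diagonal, and their Gram matrix has trace $2k-\sigma$. Since $S$ is alternating and multilinear,
$$\|S(0)\|\leq\mu_0\,k!\,(1-\sigma/2k)^k\leq\mathcal E.$$
Cauchy's estimates and the Schwarz lemma now give
$$\|S^{\rm d}(1)\|\leq\big(1+\tfrac43\alpha R^{-2}\big)\mathcal E,\qquad\|S_{21}(1)\|\leq\beta R^{-1}\mathcal E.$$

The lower left block of \eqref{crit} gives $\mu^2k!^2\nu=2\|S_{21}(1)\|^2$. As $\mu\geq\mu_0$, we get $\nu\leq2\beta^2R^{-2}$. Taking the full norm in \eqref{crit}, we also find
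$$1\leq\frac{\mu^2}{\mu_0^2}\leq e^{-\sigma}\Big[\big(1+\tfrac43\alpha R^{-2}\big)^2+2\beta^2R^{-2}\Big]\leq\exp\Big(-\sigma+\big(\tfrac83\alpha+2\beta^2\big)R^{-2}\Big).$$
So $\sigma\leq(\frac83\alpha+2\beta^2)R^{-2}$. Adding the two bounds completes the proof. $\Box$

\section{Volume-minimizing cycles}
\subsection{The unitary groups}

\hd{4.1.1. Proof of Theorem 1.4.} We are in case (U), so $\mu\geq\mu_0>1$. Take an extremal plane, with the notation of Section 3.2.

\medskip
\textbf{I.} Suppose that $\tau>k/16$. By \eqref{basic},
$$\lambda_1<\tfrac{31}{32}k+\tfrac32<0.97k.$$
At $z=1$ we have $Q\leq P/k\leq0.97I$ and $\tr Q=2$. Put $D=1.01\,Q$. Lemma 2.3 (1) gives
$$|p_I|\leq(w^*Qw)^k\leq k!\,1.01^{-k}e^{w^*Dw}.$$
We insert this in \eqref{raw} and apply Lemma 2.4 with $\delta=0.98$ and $m=2.02$. The result is
$$\mu\leq1.01^{-k}\cdot50^3\cdot100<1,$$
a contradiction.

\medskip
\textbf{II.} Suppose that $0<\tau\leq k/16$. Let $R^2=k/(4\tau)\geq4$ and $|z|=R$. Write $w=(t,y)\in E\oplus E^\perp$, and put
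$$q=1+\frac1k-\frac\sigma{2k}\geq\frac{31}{32},\qquad D=\frac F{kq}.$$
By \eqref{Qz} and \eqref{F},
$$w^*Q_zw\leq q\,(|t|^2+y^*Dy),\qquad\tr D\leq1.26,\qquad D\leq0.26\,I.$$
We have $\E|t|^{2j}=j!$ and $q^k\leq e^{1-\sigma/2}$. Integrating in $t$ only, we obtain
$$\E_t\,(w^*Q_zw)^k\leq k!\,e^{1-\sigma/2}\,e^{y^*Dy}.$$

We apply Lemma 2.4, noting that
$$e\cdot0.74^{-1.26/0.26}<12,\qquad\frac{\sqrt{1+0.26\cdot1.26}}{0.74}<1.56.$$
The compensated formula \eqref{comp} gives $|h^*S(z)h|\leq12\,\mathcal E$ for every unit vector $h$. The operator norm is at most twice the numerical radius, so $\|S_{21}(z)\|\leq24\,\mathcal E$. Formula \eqref{raw}, with $H$ supported on $E^\perp$, shows that the lower right block of $S(z)$ has norm at most $19\,\mathcal E$. Hence
$$\|S^{\rm d}(z)\|\leq\sqrt{12^2+19^2}\;\mathcal E\leq23\,\mathcal E.$$
Proposition 3.3 now yields
$$\frac k4=R^2\tau\leq\frac83\cdot23+4\cdot24^2<2366,$$
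which contradicts $k\geq10^4$.

\medskip
Therefore $\tau=0$. The frame $A_1,\ldots,A_{2k}$ is then off-diagonal, so $\mu=\mu_0=\sqrt{1+1/k}$ and the comass is one. By Lemmas 3.1 and 3.2, the $v_j$ span a complex $k$-plane, with projection $\Pi$. By \eqref{crit}, $A_0$ is a multiple of $k\,ff^*-\Pi$. So $\eta=\xi(f,V)$, where $\Pi_V=ff^*+\Pi$. All model planes are conjugate, so all of them are extremal. Inequality \eqref{main} follows by Gram--Schmidt orthogonalization. $\Box$

\hd{4.1.2. Proof of Theorem 1.5.} For variations $df\perp f$ we have
\begin{equation}\label{dc}
c^{-1}dc=i\Big(ff^*-\frac I{k+1}\Big)ds+(e^{is}-1)\,df\,f^*+(1-e^{-is})\,f\,df^*.
\end{equation}
Thus the tangent planes of $P_k$ are left translates of the planes $i\xi(f,\C^{k+1})$. The regular part of $P_k$ is connected, so $\varphi_k$ calibrates $P_k$ for one of its orientations. Formula \eqref{dc} also gives
$$\operatorname{vol}(P_k)=\sqrt{\frac k{k+1}}\;\frac{\pi^k}{k!}\int_0^{2\pi}\big(2|e^{is}-1|^2\big)^k\,ds,$$
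which is the stated value.

For uniqueness we use moving frames; rigidity questions of this type are studied in \cite{Li95b}. Let $X$ be a small connected piece of a smooth calibrated submanifold. By Theorem 1.4, $g^{-1}T_gX=i\xi(f,V)$. The line $\C f$ and the space $V$ depend smoothly on $g$, since they are the top eigenspace and the range of $P$.

Choose a unitary frame field $\Phi$ adapted to $\C f\oplus(V\cap f^\perp)\oplus V^\perp$, and put $B=\Phi^{-1}d\Phi$. Then
$$\vartheta:=\Phi^{-1}(g^{-1}dg)\Phi=\begin{pmatrix}ika&-\psi^*&0\\\psi&-iaI&0\\0&0&0\end{pmatrix},$$
where $a$ is a real $1$-form and $a,\psi_j,\bar\psi_j$ form a coframe of $X$. The Maurer--Cartan equation reads
$$d\vartheta+\vartheta\wedge\vartheta+B\wedge\vartheta+\vartheta\wedge B=0.$$
We examine its blocks.

\medskip
(1) Row by row, the blocks $(3,2)$ and $(3,1)$ are
$$B_{31}\wedge\bar\psi_j+iB_{32,j}\wedge a=0\quad(1\leq j\leq k),\qquad ikB_{31}\wedge a+\sum_jB_{32,j}\wedge\psi_j=0.$$
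The first equations force $B_{31}=\lambda a$ and $B_{32,j}=-i\lambda\bar\psi_j+\zeta_ja$ for some functions $\lambda,\zeta_j$. The last one then gives $\lambda=\zeta_j=0$. So $V$ is constant, and after a conjugation $V=\C^{k+1}$.

\medskip
(2) Put $\gamma=B_{21}$ and $\gamma'=\gamma+\psi/2$. The off-diagonal entries of the block $(2,2)$ give
$$\gamma_j'\wedge\bar\psi_l+\psi_j\wedge\bar\gamma_l'=0\qquad(j\neq l).$$
Hence $\gamma_j'$ is a combination of $\psi_j$ and $\bar\psi_l$ for every $l\neq j$. As $k\geq3$, we get $\gamma_j'=\kappa_j\psi_j$, with $\kappa_j+\bar\kappa_l=0$ for $j\neq l$. So the $\kappa_j$ all equal one imaginary function $\kappa$. There is a unique $s\in(0,2\pi)$ with $\kappa-\frac12=(e^{is}-1)^{-1}$. For this $s$ we have $\psi=(e^{is}-1)\gamma$.

\medskip
(3) Write $\nabla\psi=d\psi+B_{22}\wedge\psi+\psi\wedge B_{11}$, and define $\nabla\gamma$ in the same way. The block $(2,1)$ is
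$$\nabla\psi=i(k+1)\,a\wedge(\psi+\gamma).$$
Also $\nabla\gamma=0$, because $dB+B\wedge B=0$. Hence $(ds-(k+1)a)\wedge\gamma=0$, which gives $ds=(k+1)a$.

\medskip
Comparing with \eqref{dc}, we find $g^{-1}dg=c(s,f)^{-1}dc(s,f)$ on $X$. Therefore $X$ is an open subset of a translate $X'$ of $P_k$.

Now let $T$ be an integral cycle homologous to $P_k$ and of the same mass. Then $T$ is calibrated. We use Almgren's theorem \cite{Al00}: the support of an $m$-dimensional mass-minimizing integral cycle is a smooth minimal submanifold outside a closed set $\Sigma$ of Hausdorff dimension at most $m-2$. This submanifold is analytic, since the metric is.

Near one regular point, $\operatorname{spt}T$ agrees with a translate $X'$. Removing $\Sigma$ and the two vertices does not disconnect $X'$. Analytic continuation therefore gives $X'\subset\operatorname{spt}T$. Since the mass of $T$ equals $\operatorname{vol}(X')$, we conclude that $T=X'$. $\Box$

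\hd{4.1.3. Proof of Corollary 1.6.} Put $k=n-1$. On $SU(k+1)$ the Hodge dual $*\varphi_k$ is bi-invariant, hence closed, and it has comass one. Up to orientation, it calibrates exactly the orthogonal complements of the planes $i\xi(f,\C^{k+1})$. These are the subalgebras $\mathfrak{su}(f^\perp)$. So $SU(k)$ is volume-minimizing.

On a smooth calibrated submanifold we have $(g^{-1}dg)f=0$ for a local unit vector field $f$. Differentiating gives $(g^{-1}dg)\wedge df=0$. At each point, the component of $df$ in $f^\perp$ is therefore a real linear map $\ell:\mathfrak{su}(k)\to\C^k$ with
$$X\ell(Y)=Y\ell(X)\qquad\text{for all }X,Y.$$
If $X$ has rank two, then $Y\ell(X)$ lies in the range of $X$ for every $Y$. For $v\neq0$, the space $\mathfrak{su}(k)v$ has real dimension $2k-1>4$. Hence $\ell(X)=0$. The elements of rank two span $\mathfrak{su}(k)$, so $\ell=0$.

Thus $\C f$ is locally constant, and the submanifold lies locally in a translate of $SU(k)$. The last two paragraphs of 4.1.2 complete the proof. $\Box$

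\subsection{The orthogonal groups}

\hd{4.2.1. Proof of Theorem 1.7.} We are in case (O), so $\mu\geq\mu_0>2^{-k}$. Take an extremal plane, with the notation of Section 3.2. All the matrices $A_j(z)$ are skew-symmetric, so Lemma 2.3 (2) applies. The letter $C$ denotes absolute constants, independent of $k$ and $N$, and $k$ is assumed to be large.

\medskip
\textbf{I.} Suppose that $\tau>k/100$ or $\lambda_1>0.52k$. By \eqref{basic}, the numbers $q_j=\lambda_j/k$ satisfy
$$q_1q_2\leq0.2497,\qquad q_1\leq1+1/k.$$
For $j=1,2$ put $q_j'=\max\{q_j,1/8\}$. Then also $q_1'q_2'\leq0.2497$.

Let $\widetilde Q$ have the eigenvectors of $P$, with eigenvalues $\tilde q_1=1$ and $\tilde q_j=q_j/q_2'$ for $j\geq2$. Then
$$\widetilde Q\leq I,\qquad\tr\widetilde Q\leq18,\qquad q_jq_l\leq q_1'q_2'\,\tilde q_j\tilde q_l\quad(j<l).$$
At $z=1$ we have $Q\leq P/k$. So the Cauchy--Binet formula gives
$$\Delta\leq\sqrt{0.2497\,\det W^T\widetilde QW}\leq0.4998\,w^*\widetilde Qw.$$
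Formula \eqref{raw} and Lemma 2.4, with $D=0.9999\,\widetilde Q$, yield
$$\mu\leq C\,(0.4998/0.9999)^k<2^{-k},$$
a contradiction.

\medskip
\textbf{II.} Suppose that $0<\tau\leq k/100$ and $\lambda_1\leq0.52k$. Let $R^2=k/(25\tau)\geq4$ and $|z|=R$. Put
$$\Lambda=\frac1k\Big(I+\sum u_j^*u_j\Big),\qquad q=\frac12\tr\Lambda=\frac12\Big(1+\frac2k-\frac\sigma{2k}\Big)\geq0.49.$$
The matrices $\Lambda$ and $F$ are real. Since $\Lambda\leq(0.52+1/k)I$, both eigenvalues of $\Lambda$ lie in $[0.9q,1.1q]$.

Split $w=(t,y)$ and $W=\binom TY$ according to $E\oplus E^\perp$. Let $s_1\geq s_2$ be the singular values of the $2\times2$ matrix $\Lambda^{1/2}T$, and put
$$\kappa=\min\{s_1/s_2,\,2\},\qquad\Theta=\max\big\{s_1s_2,\ \tfrac25(s_1^2+s_2^2)\big\}\geq\tfrac16\|T\|^2.$$
In \eqref{inf} choose the symmetric $g$ with eigenvalues $\kappa^{-1/2},\kappa^{1/2}$ on the corresponding right singular vectors. We have $\frac12(s_1^2/\kappa+\kappa s_2^2)\leq\Theta$, so \eqref{Qz} gives
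$$\Delta\leq\Theta+\frac1k\tr Y^TFY=\Theta+\frac2k\,y^*Fy.$$

Next, split $h^*A_j(z)w$ and $h^*A_j(z)^*w$ into the contributions of the three nonzero blocks. We use \eqref{bessel} for the block acting on $t$ and the Cauchy--Schwarz inequality for the other two. This gives
$$L_h\leq6\big(|t|^2+y^*Uy+R^2y^*Gy\big)\leq3\|T\|^2+6\,y^*Fy.$$
Consequently $|p_I|$ and $|p_{I-hh^*}|$ are both at most $\Psi^k$, where
$$\Psi=\Big(1+\frac9k\Big)\Theta+\frac5k\,y^*Fy.$$

For a real standard Gaussian $2\times2$ matrix, $\E|\det T|^j=j!$ and $\E\|T\|^{2j}=2^j(j+1)!$. Hence, for all $j\geq0$,
$$\E\,\Theta^j\leq q^jj!+(0.88q)^j(j+1)!\leq5\,q^jj!.$$
Expanding $\Psi^k$ by the binomial theorem and integrating in $T$, we get
$$\E_T\Psi^k\leq5e^9\,k!\,q^ke^{y^*Dy}\leq C\,\mathcal E\,e^{y^*Dy},\qquad D=\frac{5F}{kq}.$$

By \eqref{F}, $D\leq\frac12I$ and $\tr D\leq11$. So \eqref{comp} and Lemma 2.4 give $\|S(z)\|_{\op}\leq C\mathcal E$. This bounds the norms of the upper left and lower left blocks, which have rank at most two. Formula \eqref{raw}, with $H$ supported on $E^\perp$, bounds the norm of the lower right block by $C\mathcal E$. Proposition 3.3 now gives $k/25\leq C$, which is false for large $k$.

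\medskip
Therefore $\tau=0$ and $\mu=\mu_0$. The theorem follows from Lemma 3.2. $\Box$

\hd{4.2.2. Proof of Corollary 1.8.} Let $N=k+2$. The matrices that are off-diagonal for a given core form a space of dimension $2k$. By 4.2.1, an extremal plane contains this space. In the proof of Lemma 3.2 we then have $H=I=\bar H$ on $E^\perp$, so $S$ is supported on $E$. By \eqref{crit}, $i\eta$ is the orthogonal complement of a conjugate of $\mathfrak{so}(k)$ in $\mathfrak{so}(k+2)$. A multiple of $*\varphi_k$ therefore calibrates $SO(k)$.

Let $N\geq2k+2$, so that the comass is $2^{\frac12-k}$. After complexification, the inclusion $\mathfrak{su}(k+1)\subset\mathfrak{so}(2k+2)$ becomes $iA\mapsto i\,(A\oplus(-\bar A))$. It multiplies lengths by $\sqrt2$. For odd $k$ it multiplies $\varphi_k$ by $2$. By \eqref{dc} and Lemma 3.1, the value of $|\varphi_k|$ on the unit tangent planes of the image of $P_k$ is
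$$2\cdot2^{-(2k+1)/2}=2^{\frac12-k}.$$
So this image is calibrated. $\Box$

\end{document}
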